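\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Energy transfer at maximal speed on irrational tori]{Energy transfer at maximal speed for the cubic nonlinear Schr\"odinger equation on every irrational torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Irrational tori have few resonances, and the defocusing cubic nonlinear Schr\"odinger equation (NLSE) is expected to transfer energy less efficiently on them than on the square torus. We show that, at fixed energy, irrationality restricts neither where the energy can go nor the order of the time it needs to get there. On every irrational flat two-torus, rectangular or not, and for arbitrarily large $N$, any distribution of kinetic energy at frequency scale $N$ can be turned approximately into any other one of the same total energy in time $O(N)$, by solutions of uniformly small amplitude. This time is optimal up to a factor $N^\epsilon$. Consequently the exponent $s-1$ in the linear a priori bound for the $H^s$ norm cannot be lowered on any such torus.
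\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec.intro}

We study the defocusing cubic NLSE
\begin{align}\label{NLS}
\left\{\begin{array}{ll} i\partial_t\psi=-\Delta\psi+|\psi|^2\psi, & X\in\T_L,\ t\in\R,\\ \psi(0)=\psi_0\in H^s(\T_L).\end{array}\right.
\end{align}
Here $L$ is a lattice in $\R^2=\C$, and $\T_L$ is the flat torus whose characters are $e^{i\xi\cdot X}$, $\xi\in L$. All tori carry their normalized measure, and $\|\cdot\|_s$ is the $H^s$ norm. Smooth solutions are global and bounded in $H^1$. The basic question is how their kinetic energy can move among the frequencies, and how fast.

On the square torus, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} used resonant rectangles to produce arbitrarily large growth of $\|\psi\|_s$ for $s>1$; see also \cite{CF,GK}. In the opposite direction, $\|\psi(t)\|_s$ grows at most polynomially \cite{B96,St}. For integer $s$, the exponent $s-1+\epsilon$ follows on every flat two-torus from \cite{PTV} and \cite{BD}. This exponent corresponds to a fixed amount of energy reaching frequency $N$ in time $N$. Recently Chen \cite{C1} constructed unbounded orbits on the square torus, and announced \cite{C2} that the exponent $s-1$ is sharp there.

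We call $L$ and $\T_L$ \emph{irrational} if
\[
L\cap iL=\{0\},
\]
that is, if $L$ has no square sublattice. For $L=\omega_1\Z\times\omega_2\Z$ this means $\omega_1/\omega_2\notin\mathbb Q$, as in \cite{SW}. The class contains every lattice on which $|\xi|^2$ is not proportional to an integral form.

There is much evidence that transfer is harder on such tori. Staffilani and Wilson \cite{SW} observed that, when $\omega_1^2/\omega_2^2$ is irrational, the resonances decouple into one-dimensional ones. They deduced that data of size $\varepsilon$ supported in a fixed box of frequencies essentially remain there up to time $\varepsilon^{-2}$, and suggested that some features of the integrable one-dimensional equation might survive. The analysis and simulations of \cite{HPSW} also indicate weaker transfer. Bernier and Camps \cite{BC} proved long time stability of typical small solutions on suitable non-rectangular tori. In three dimensions, and for powers between cubic and quintic, Deng and Germain \cite{DG} obtained better growth exponents on generic tori. Giuliani and Guardia \cite{GG} did construct arbitrarily large finite growth on almost every rectangular torus, by a quasi-resonant version of \cite{CKSTT}. It is therefore natural to ask whether irrationality slows down the fastest transfers, or forbids some of them.

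We show that it does neither. Define the \emph{spectrum of $\psi$ at scale $N$} to be the measure
\[
\cS_N[\psi]:=\sum_{\xi\in L}|\xi|^2|\hat\psi(\xi)|^2\,\delta_{\xi/N}
\]
on $\R^2$. For finite measures, let $d(\mu,\nu)$ be the supremum of $\int f\,d(\mu-\nu)$ over $1$-Lipschitz functions with $|f|\le1$.

\begin{theorem}\label{mainthm}
Let $L$ be irrational, $s>1$ and $\delta>0$. Let $\mu,\nu$ be compactly supported positive measures on $\R^2$ with the same finite mass $E>0$, with $\mu$ supported in $\{|\xi|\le 1\}$. There is $T>0$ such that, for arbitrarily large $N$, there is a trigonometric polynomial $\psi_0$ whose solution satisfies
\begin{enumerate}
\item[(a)] $d(\cS_N[\psi(0)],\mu)<\delta$ and $d(\cS_N[\psi(TN)],\nu)<\delta$;
\item[(b)] $\|\psi(t)\|_{L^\infty}<\delta$ for $0\le t\le TN$;
\item[(c)] $\int|\xi|^{2s-2}\,d\cS_N[\psi_0]\le 2E$.
\end{enumerate}
\end{theorem}

No Diophantine or Liouville condition is imposed, and $E$ may be as small as we like. The time scale is essentially the shortest possible.

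\begin{proposition}\label{speed}
Let $L$ be any lattice, $f\in C_c^\infty(\R^2\setminus\{0\})$ and $R,\epsilon>0$. For all smooth solutions with $\|\psi_0\|_1\le R$ and all $N\ge1$,
\[
\Big|\int f\,d\cS_N[\psi(t)]-\int f\,d\cS_N[\psi(0)]\Big|\le C_{L,f,R,\epsilon}\,(1+|t|)\,N^{-1+\epsilon}.
\]
\end{proposition}

Polynomial upper bounds are obtained by iterating an estimate on the increment of a norm over a short time interval. When the constant in this estimate depends only on the mass and the energy, the outcome has the form \eqref{affine} below. The next statement rules out any gain from irrationality in such bounds.

\begin{corollary}\label{sharp}
Let $L$ be irrational, $s>1$ and $R>0$. Suppose that there are $C$ and $\vartheta$ such that every smooth solution with $\|\psi_0\|_1\le R$ satisfies
\begin{align}\label{affine}
\|\psi(t)\|_s\le C\big(\|\psi_0\|_s+t^{\vartheta}\big),\qquad t\ge1 .
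\end{align}
Then $\vartheta\ge s-1$.
\end{corollary}

\begin{remark}
When $\omega_1^2/\omega_2^2\notin\mathbb Q$, the exact resonances of every order conserve $\|\partial_1\psi\|_{L^2}$ and $\|\partial_2\psi\|_{L^2}$ separately. Theorem \ref{mainthm} converts almost all of the first quantity into the second. There is no conflict with \cite{SW}, where the frequency box is fixed and the amplitude tends to zero. Here the energy is fixed and the frequency tends to infinity.

Our data depend on $N$, and their $H^s$ norms are not bounded as $N\to\infty$. Thus we do not construct an unbounded orbit, and we do not exclude better exponents in bounds whose constants depend arbitrarily on $\|\psi_0\|_s$.
\end{remark}

The transfer is carried out by waves of amplitude about $1/N$, which interact in triples through a small one-dimensional solution. The idea of coupling the sides of a tree of right triangles through harmonics of such a solution is due to Chen \cite{C1,C2}, on the square torus. So is the idea of producing each harmonic from its own group of Birkhoff coordinates. Almost square sublattices of rectangular lattices were used in \cite{GG}.

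Two new difficulties appear on a general torus. First, the triangles miss resonance by real numbers of order one, over which we have little control. We absorb these defects with a background that stays small in $H^1$ and converges as $N\to\infty$. Irrationality helps here, since it makes the defects distinct, so that each triangle can be addressed separately. Second, no invariant subspace contains both the background and the waves while excluding the low transverse modes. These modes may be unstable, with growth $e^{cN}$ on our time interval. We do not try to prove that they are stable. Instead we lift the equation to a three-dimensional torus and use an arithmetic property of the sublattice to show that they are out of reach.

Section \ref{sec.primer} recalls the Birkhoff coordinates, and Section \ref{sec.background} uses them to build the background. The sublattices and the trees are constructed in Section \ref{sec.resonances}. Section \ref{sec.normal} contains the lifting and the main linear estimate. In Section \ref{sec.dynamics} we analyze a finite system and compare it with \eqref{NLS}. Theorem \ref{mainthm} and Corollary \ref{sharp} are proved in Section \ref{sec.proof}, and Proposition \ref{speed} in Appendix \ref{app.A}.

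\section{Primer on Birkhoff Coordinates}\label{sec.primer}

Let $\T=\R/2\pi\Z$ and $D=-i\partial_x$. After multiplication by a phase, the one-dimensional equation reads
\begin{align}\label{1d}
i\partial_tq=D^2q+\big(|q|^2-2\|q\|_{L^2}^2\big)q,\qquad x\in\T .
\end{align}
We use the following facts from \cite{GrK} and \cite[Theorem 18.1, Corollary 18.2]{M}. They are collected, in the present normalization, in \cite[Section 2.1]{C1}.

\begin{enumerate}
\item[(B1)] There is a real analytic diffeomorphism $\Phi:L^2(\T)\to\ell^2(\Z)$, $q\mapsto z$, with inverse $\Psi$. It restricts to a real analytic diffeomorphism between the Sobolev spaces of each positive integer order. We have $\|\Phi(q)\|_{\ell^2}=\|q\|_{L^2}$, and $d\Phi(0)$ is the Fourier transform.
\item[(B2)] $\Phi(e^{i\phi}q(\cdot+x))_n=e^{i\phi+inx}\Phi(q)_n$.
\item[(B3)] With $I_n=|z_n|^2$, equation \eqref{1d} becomes
\[
i\dot z_n=\omega_n(I)z_n,\qquad \omega_n(I)=n^2+\chi_n(I).
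\]
The map $\chi$ extends to an analytic map from a neighborhood of $0$ in $\ell^1$ to $\ell^\infty$, with $\chi(0)=0$ and $d\chi(0)=-\mathrm{Id}$.
\end{enumerate}

By (B2), $\Psi$ is odd. Let $f,f',f''$ be distinct integers and $n=f+f'-f''$. The coefficient of $z_fz_{f'}\bar z_{f''}$ in the Taylor series of $\Psi$ is
\begin{align}\label{cubic}
\frac{2e^{inx}}{f^2+f'^2-f''^2-n^2}=-\frac{e^{inx}}{(f-f'')(f'-f'')}.
\end{align}
To see this, insert $q=\Psi(z)$ in \eqref{1d}, and note that $\chi$ and the mass term only produce monomials containing some $|z_k|^2$.

For a finite set $S\subset\Z$, $I\in(0,\infty)^S$ and $\theta\in\T^S$, put
\[
q_I(\theta,\cdot):=\Psi\big((\sqrt{I_n}e^{-i\theta_n})_{n\in S}\big),\qquad
Q_I(\theta):=\int q_I(\theta,x)\,dx=\sum_{\ell\in\Z^S}Q_\ell(I)e^{-i\ell\cdot\theta},
\]
where the coordinates outside $S$ are zero. We write $\omega(I)=(\omega_n(I))_{n\in S}$, so that $q_I(\theta+\omega(I)t)$ solves \eqref{1d}. By (B2), $q_I(\theta,x)=q_I((\theta_n-nx)_n,0)$. Hence $q_I(\theta,x)$ is jointly real analytic in $(I,\theta,x)$. Also by (B2), $Q_\ell=0$ unless $\sum_n\ell_n=1$.

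\section{The Background}\label{sec.background}

We construct a small solution of \eqref{1d} whose mean contains prescribed time frequencies, with prescribed relative amplitudes.

\begin{proposition}\label{background}
Let $\tau_1,\dots,\tau_{n_0}$ be distinct nonzero reals, let $c_1,\dots,c_{n_0}$ be nonzero reals, and let $\varepsilon>0$. There exist a positive integer $p$, a finite set $S$, $I\in(0,\infty)^S$, $\theta^0\in\T^S$ and $\kappa>0$ such that $\sup_\theta\|q_I(\theta)\|_{H^1}<\varepsilon$ and the following holds.

If $\tau_j^N\to p^2\tau_j$ as $N\to\infty$, then there are $I_N\to I$ such that, for large $N$, all $j$ and all $t$,
\begin{align}\label{signal}
2Q_{I_N}\big(\theta^0+\omega(I_N)t\big)e^{-i\tau_j^Nt}=-i\kappa c_j+\mathcal E_j^N(t)+\frac{d}{dt}\mathcal O_j^N(t),
\end{align}
where $|\mathcal E_j^N|\le\varepsilon\kappa$ and $\mathcal O^N_j$ is bounded uniformly in $N$ and $t$.
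\end{proposition}

\begin{proof}
We will choose $\rho>0$ small, then $p$ large, then $\kappa$ small.

\emph{Step 1: the sites.} The \emph{low sites} are
\[
f_j=4^j,\qquad f_j'=2\cdot4^j,\qquad f_j''=f_j+f_j'-1 .
\]
By simultaneous recurrence of the sequences $p^2\tau_j/2$ modulo $1$, a standard consequence of Weyl's theorem, there are arbitrarily large $p$ and integers $n_j$ with $|p^2\tau_j-2n_j|<\rho/4$ for all $j$. The \emph{high sites} are
\[
g_j:=n_j-(f_j-1)(f_j'-1)\qquad\text{and}\qquad g_j+1 .
\]
For large $p$ the $|g_j|$ are large and all $5n_0$ sites are distinct. They form $S$. Let $\ell^j\in\Z^S$ equal $1$ at $f_j,f_j',g_j$, equal $-1$ at $f_j'',g_j+1$, and vanish elsewhere. Then $\sum_n\ell^j_nn^2=-2n_j$. By (B3), the equations
\begin{align}\label{tune}
\ell^j\cdot\omega(I)=-p^2\tau_j,\qquad 1\le j\le n_0,
\end{align}
take the form
\[
I_{f_j''}=I_{f_j}+I_{f_j'}+I_{g_j}-I_{g_j+1}+(2n_j-p^2\tau_j)+O(\rho^2)
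\]
when all actions are at most $3\rho$. The last term has derivative $O(\rho)$, and the constants do not depend on $p$. Set $I_{f_j}=I_{f_j'}=\rho$. For any high actions in $[0,\rho/4]$, the contraction principle gives a solution with $I_{f_j''}\in[\rho,3\rho]$, depending continuously on them. Let $I^0$ be the solution with zero high actions.

\emph{Step 2: the harmonic $\ell^j$ is present.} Put
\[
P(z):=\int\big(|\Psi(z)|^2-2\|z\|_{\ell^2}^2\big)\Psi(z)\,dx,
\]
and let $P_\ell(I)$ be its Fourier coefficients in $\theta$. Integrating \eqref{1d} in $x$ gives $(\ell\cdot\omega)Q_\ell=P_\ell$. From the Taylor series,
\[
P_{\ell^j}(I)=\big(I_{f_j}I_{f_j'}I_{f_j''}I_{g_j}I_{g_j+1}\big)^{1/2}C_j(I)
\]
with $C_j$ analytic. We claim that $C_j(I^0)\ne0$.

Consider $\partial_{z_{g_j}}\partial_{\bar z_{g_j+1}}P$ with all high coordinates set to zero. It is a holomorphic function of the complexified low coordinates. It is bounded on a fixed polydisc, uniformly in $p$. Indeed, in each term the differentiated factors, of which there are at most two, are bounded in $L^2$ by (B1), and the other factors are bounded in $H^1$. Cauchy's estimates give $C_j(I^0)=C_j(0)+O(\rho)$, uniformly in $p$.

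Now $C_j(0)$ is the coefficient of $z_{f_j}z_{f_j'}z_{g_j}\bar z_{f_j''}\bar z_{g_j+1}$ in $\int|\Psi|^2\Psi$. In each contribution, one factor is cubic and the other two are linear. Nine triples of sites can form the cubic factor, and each contributes twice its coefficient in \eqref{cubic}. For every triple except $(f_j,f_j',f_j'')$, the denominator contains the difference of a high site and a low site. Thus
\[
C_j(0)=-\frac{2}{(f_j-f_j'')(f_j'-f_j'')}+O(|g_j|^{-1}).
\]
The claim follows for $\rho$ small and $p$ large.

\emph{Step 3: the amplitudes.} By Step 2 and \eqref{tune}, we can take $I_{g_j}=I_{g_j+1}$ to be a suitable fixed multiple of $\kappa$ and obtain
\begin{align}\label{sizes}
2|Q_{\ell^j}(I)|=\kappa|c_j|+o(\kappa),\qquad \sum\nolimits^{*}|Q_\ell(I)|=O(\kappa^3)\qquad(\kappa\to0).
\end{align}
Here $\sum^*$ runs over the $\ell$ for which the sum of $|\ell_n|$ over the high sites is at least $6$. The second estimate holds because the Taylor series converges absolutely. If $\rho$ is small, and then $\kappa$ is small, we have $\sup_\theta\|q_I(\theta)\|_{H^1}<\varepsilon$. Fix $\kappa$ so that, in addition, both errors in \eqref{sizes} are less than $\varepsilon\kappa/8$.

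By (B3), $I\mapsto\omega(I)$ is a local diffeomorphism of $\R^S$. We can therefore move $I$ slightly, keeping \eqref{tune} and these strict inequalities, so that $\omega(I)$ is a generic point of the affine space defined by \eqref{tune}. Then $\ell\cdot\omega(I)=-p^2\tau_j$ forces $\ell=\sum_im_i\ell^i$. The $m_i$ are integers, since the $\ell^i$ have disjoint supports and entries $\pm1$. If $Q_\ell\neq0$, then $\sum m_i=1$. As the $\tau_i$ are distinct, either $\ell=\ell^j$, or $\sum|m_i|\ge3$ and $\ell$ occurs in $\sum^*$. Choose $\theta^0$ so that each $Q_{\ell^j}(I)e^{-i\ell^j\cdot\theta^0}$ is a positive multiple of $-ic_j$.

Finally, choose $I_N\to I$ with $\ell^j\cdot\omega(I_N)=-\tau_j^N$, and expand the left side of \eqref{signal}. The term $\ell^j$ is constant in $t$. Its difference from $-i\kappa c_j$, the terms in $\sum^*$, and a sufficiently distant tail of the series form $\mathcal E^N_j$. There remain finitely many exponentials, whose frequencies have nonzero limits. Their sum has a uniformly bounded primitive.
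\end{proof}

\section{Resonances}\label{sec.resonances}

\subsection{Almost square sublattices}
A pair $a,b\in L$ determines a real linear map $A$ with $A1=a$ and $Ai=b$, so that $A(\Z[i])\subset L$. Explicitly,
\[
Az=\lambda z+\lambda'\bar z,\qquad \lambda=\tfrac12(a-ib),\quad\lambda'=\tfrac12(a+ib).
\]
If $L$ is irrational and $a\ne0$, then $|\lambda'|=|b-ia|/2\ne0$. We have
\begin{align}\label{dot}
Av\cdot Av'=(|\lambda|^2+|\lambda'|^2)\,v\cdot v'+2\re(\lambda\bar\lambda'vv').
\end{align}

\begin{lemma}\label{lattice}
Let $L$ be irrational and $c=1/30$. There are $e\in L\setminus\{0\}$ and a sequence of such maps, with $N:=|\lambda|\to\infty$ and $|\lambda\lambda'|\asymp1$, for which
\begin{align}\label{far0}
\dist(A\alpha,\R e)>N^c\qquad\text{for all }\alpha\in\Z[i],\ 0<|\alpha|\le N^c .
\end{align}
\end{lemma}

\begin{proof}
\emph{Case 1: there are pairs with $|a|\to\infty$ and $|b-ia|\le|a|^{-3}$.} Let $A_0,\lambda_0,\lambda_0'$ belong to such a pair, and put $G=|\lambda_0\lambda_0'|^{-1/2}\gtrsim|a|$. For $g\in\Z[i]$ with $G\le|g|\le2G$, the map $Az=A_0(gz)$ has $1\le|\lambda\lambda'|\le4$ and $N\lesssim G^2$. So $N^c\le G^{3c}$.

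Fix any $e\neq0$ in $L$. For each $\alpha\ne0$, the inequality $\dist(A_0(g\alpha),\R e)\le G^{3c}$ confines $g$ to a strip of width $O(G^{3c})$. Summing over $|\alpha|\le G^{3c}$, we exclude only $O(G^{1+9c})=o(G^2)$ values of $g$. Any other value gives \eqref{far0}.

\emph{Case 2: there are no such pairs.} Since $b\neq ia$, we then have
\begin{align}\label{dioph}
|b-ia|\gtrsim|a|^{-3}\qquad\text{for all }a,b\in L,\ a\neq0 .
\end{align}
Among the points $ia$ with $a\in L$ and $|a|\le R$, two are within $C/R$ of each other modulo $L$. This gives pairs with $|a|\to\infty$ and $|b-ia|\lesssim1/|a|$. Multiplying each pair by a suitable positive integer, we get $|\lambda\lambda'|\asymp1$.

Let $e_1,e_2$ be a basis of $L$ and $e_3=e_1+e_2$. It suffices to show that, for large $N$, \eqref{far0} holds for one of the $e_j$. Suppose not. Then there are $\alpha_j\in\Z[i]$ with $0<|\alpha_j|\le N^c$, and reals $r_j$ with $|r_j|\gtrsim1$, such that
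\[
(\lambda/N)\alpha_j=r_je_j+O(N^{c-1}),\qquad j=1,2,3.
\]
The $\alpha_j$ are pairwise non-parallel. So $d_3\alpha_3=d_1\alpha_1+d_2\alpha_2$ with nonzero integers $|d_j|\le N^{2c}$. Put $r=d_3r_3$ and $\beta_j=d_j\alpha_j$. Comparing coordinates in the basis $e_1,e_2$, we find
\[
(\lambda/N)\beta_j=re_j+O(N^{3c-1}),\qquad j=1,2 .
\]
There are also integers $|k_j|\le N^{6c}$, with $k_0\ne0$, such that $k_0i\beta_1=k_1\beta_1+k_2\beta_2$. Since $|r|\gtrsim1$,
\[
|k_1e_1+k_2e_2-ik_0e_1|\lesssim N^{9c-1}.
\]
By \eqref{dioph} the left side is $\gtrsim N^{-18c}$. This is impossible for large $N$, because $27c<1$.
\end{proof}

Theorem \ref{mainthm} is invariant under rotations and under the scaling $\psi\mapsto r\psi(r^2t,rX)$. We may therefore assume that $e=1$, so that $\Z\subset L$. From now on $N$ runs through a subsequence along which
\[
\lambda/N\to\zeta,\qquad \lambda\bar\lambda'\to\gamma\ne0 .
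\]
We set $\Lambda:=N^{1/64}$. For large $N$, \eqref{far0} implies
\begin{align}\label{far}
\alpha\in\Z[i]\setminus\{0\},\quad|\im A\alpha|<\Lambda\qquad\Longrightarrow\qquad|\re A\alpha|\ge\tfrac12N\Lambda^2 ,
\end{align}
since such an $\alpha$ has $|\alpha|>\Lambda^2$.

\subsection{Trees}
Let $\mathcal C$ be the circle $|z-\frac12|=\frac12$. A \emph{splitting} of $v\in\C$ is a pair $v'=zv$, $v''=(1-z)v$ with $z\in\mathcal C$. Thus $v=v'+v''$ and $v'\cdot v''=0$. We call $(v;v',v'')$ a \emph{triad}, $v$ the parent, and $v',v''$ its children, or siblings.

A \emph{tree of depth $J$} is obtained from a root $v_*$ by $J$ rounds, in each of which all the current leaves are split. The \emph{level} of a vertex is its distance to the leaves. On each level, $\sum|v|^2=|v_*|^2$. The \emph{leaf measure} of the tree is
\[
E\sum_{\text{leaves }v}\frac{|v|^2}{|v_*|^2}\,\delta_{\zeta v}.
\]
A \emph{double tree} $\cV$ consists of two trees of the same depth with a common root.

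\begin{lemma}\label{tree}
For every $\delta'>0$ there is a double tree $\cV\subset\mathbb Q(i)$ whose leaf measures are within $\delta'$ of $\mu$ and $\nu$ respectively. The leaves of the first tree lie in the unit disc, and:
\begin{enumerate}
\item[(T1)] the vertices are distinct, and $\re(\zeta v)\ne0$ and $v+v'\ne0$ for all $v,v'\in\cV$;
\item[(T2)] $v\cdot v'=0$ only if $v,v'$ are siblings;
\item[(T3)] for $v\ne v'$, we have $v'\cdot(v-v')=0$ only if $v'$ is a child of $v$;
\item[(T4)] the numbers $\re(\gamma v'v'')$ attached to the triads are nonzero and distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
We first ignore (T1)--(T4) and rationality. By approximation, assume that $\mu=E\sum_km_k\delta_{\zeta\xi_k}$ is a finite sum with $0<|\xi_k|<1$. Take $v_*\in\Z[i]$ of large length $R$, with $\re(\zeta v_*)\ne0$.

A splitting can divide $|v|^2$ in any proportion. So we can split $v_*$ repeatedly to obtain, for each $k$, exactly $\lfloor m_kR^2/|\xi_k|^2\rfloor$ vectors of length $|\xi_k|$ and one shorter vector. The shorter vectors have total weight $O(R^{-2})$.

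Next we turn each vector of length $|\xi_k|$ to the direction of $\xi_k$. We use $n$ successive splittings, each time following a child that makes an angle at most $\pi/n$ with its parent. The length is multiplied by at least $\cos^n(\pi/n)$, which tends to $1$. So the other children have small total weight. For $R$ and $n$ large, the leaves give a measure close to $\mu$, and they all lie in the open unit disc. Treat $\nu$ in the same way, with the same root. Then add splittings with $z=1$ until all leaves have the same depth.

Now perturb the parameters $z$ of all the splittings. Each of (T1)--(T4) asks that finitely many real analytic functions on a product of circles be nonzero. Since $\mathcal C\cap\mathbb Q(i)$ is dense in $\mathcal C$, it suffices to check that none of them vanishes identically.

A vertex is any of its ancestors times a product of independent points of $\mathcal C$. A nonempty product can take the values $0$, $1$ and $\frac{1+i}2$, and a product of at least two factors can take the value $\frac i2$. The value $1$ shows that $\re(\zeta v)\not\equiv0$. For two different vertices there are three cases.
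\begin{itemize}
\item $v'=zv$ descends from $v$. Then $v\pm v'$, $v\cdot v'$ and $v\cdot(v'-v)$ are clearly not identically zero. Unless $v'$ is a child of $v$, neither is $v'\cdot(v-v')=(\re z-|z|^2)|v|^2$, as $z=\frac i2$ shows.
\item $v=zu$ and $v'=z'u'$, where $u,u'$ are siblings. The values $z=z'=1$ settle (T1) and (T3). If $v,v'$ are not siblings, one product is nonempty, and changing it to $\frac{1+i}2$ settles (T2).
\item $v=zv_*$ and $v'=z'v_*$ lie in different trees. Use $(z,z')=(0,1)$ and $(1,1)$.
\end{itemize}
Finally, $v'v''=z(1-z)v^2$ traces a circle as the parameter $z$ of the triad varies. So $\re(\gamma v'v'')$ is not constant in $z$ when $v\neq0$. Of any two triads, one does not depend on the parameter of the other. This gives (T4).
\end{proof}

Properties (T1)--(T4) are preserved when $\cV$ is multiplied by a positive integer.

\section{Normal Forms}\label{sec.normal}

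In this section and in Section \ref{subsec.approx} we fix $T>0$, a finite set $S$, and actions $I_N\to I\in(0,\infty)^S$, with $\sum I_n$ smaller than an absolute constant. We write
\[
q=q_{I_N},\quad Q=Q_{I_N},\quad \omega=\omega(I_N),\quad m=\|q\|^2_{L^2},\quad V=2(|q|^2-m).
\]
Constants may depend on these data, and later on the tree, but not on $N$, which is large. The functions $q$, and their derivatives in $\theta$, extend holomorphically in $x$ to a fixed strip, with uniform bounds.

\subsection{The lifted equation}
Consider functions
\[
U(x,y)=\sum_{\alpha\in\Z[i]}U_\alpha(x)e^{i\alpha\cdot y}\qquad\text{on }\T\times\T^2 .
\]
Let $\cH$ multiply $e^{ikx+i\alpha\cdot y}$ by $|k+A\alpha|^2$. The equation
\begin{align}\label{lift}
i\partial_tU=\cH U+(|U|^2-2M)U,\qquad M:=\|U(0)\|_{L^2}^2,
\end{align}
conserves the $L^2$ norm. If $U$ is a smooth solution, then
\begin{align}\label{project}
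\psi(t,X)=e^{-2iMt}\sum_\alpha U_\alpha(t,X_1)e^{iA\alpha\cdot X}
\end{align}
solves \eqref{NLS}. A low frequency of $\psi$ that is not real can only come from a pair $(k,\alpha)$ with $|k|\gtrsim N\Lambda^2$, by \eqref{far}. We exploit this with a shrinking radius of analyticity, as in the Cauchy--Kovalevskaya theorem. For $0\le t\le TN$ and $k\in\R$, let
\[
\varpi_t(k):=\Big(1+\frac{|k|}\Lambda\Big)\exp\Big(\Big(2-\frac t{TN}\Big)\frac{|k|}{\Lambda}\Big),\qquad
|U|_t:=\sum_\alpha\|\varpi_t\hat U_\alpha\|_{\ell^2(\Z)} .
\]
Write $\|\cdot\|_{\mathcal A}$ for the sum of the moduli of the Fourier coefficients. The Cauchy--Schwarz and Young inequalities give
\begin{align}\label{algebra}
\|U\|_{\mathcal A}\le C\Lambda^{1/2}|U|_t,\qquad|UU'|_t\le C\Lambda^{1/2}|U|_t|U'|_t .
\end{align}
By the usual fixed point argument, a smooth solution of \eqref{lift} continues as long as $|U(t)|_t$ stays bounded, and this quantity is continuous in $t$.

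We say that a function is $O_{\rm an}(\varrho)$ if it involves a fixed finite set of $\alpha$, and is holomorphic and bounded by $C\varrho$ in a fixed strip in $x$. Such a function has norm $O(\varrho)$ for $|\cdot|_t$, and so does the operator of multiplication by it.

\subsection{The linearized equation}

\begin{lemma}\label{linear}
Let $t_1\le TN$, and let $\theta(t)$ be a $C^1$ path with $|\dot\theta-\omega|\le N^{-1}$ on $[0,t_1]$. Suppose that $|r(t)|_t$ is bounded and
\begin{align}\label{lineq}
i\partial_tr=\cH r+V(\theta)r+q(\theta)^2\bar r+G+G',
\end{align}
where $G'=O_{\rm an}(1)$ is independent of $y$. Then, for $t\le t_1$,
\[
|r(t)|_t\le C\Big(|r(0)|_0+\int_0^t|G(t')|_{t'}\,dt'+\sup_{t'\le t}\|r_0(t')\|_{L^2}+N^{-2}\Big),
\]
where $r_0$ is the component $\alpha=0$ of $r$.
\end{lemma}

\begin{proof}
Fix $\alpha$. All constants will be independent of it. The pair $Z=(r_\alpha,\overline{r_{-\alpha}})$ solves
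\[
i\dot Z=\Sigma\Big(h(D)+\begin{pmatrix}V&q^2\\\bar q^2&V\end{pmatrix}\Big)Z+\text{forcing},\qquad\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
where $h(k)=|k+A\alpha|^2$. We regard operators as matrices indexed by $\mathbf a=(k,\pm)$. Then $\Sigma h$ is diagonal, with entries $h_{\mathbf a}=\pm h(k)$. Call $B$ \emph{Hamiltonian} if $\Sigma B$ is self-adjoint. Call the entry $(\mathbf a,\mathbf b)$ \emph{resonant} if $|h_{\mathbf a}-h_{\mathbf b}|<\Lambda$. For a small fixed $\delta_0>0$, write $B=O(\varrho)$ if
\[
\sum_{j\in\Z}e^{\delta_0|j|}\sup_{k,\theta}|\partial_\theta^\beta B(k+j,k)|\le C_\beta\varrho\qquad\text{for every multi-index }\beta .
\]
These bounds are stable under products. They imply that $B$ has norm $O(\varrho)$ on $\ell^2$, with or without the weight $\varpi_t$.

\emph{Step 1: averaging.} Assume for the moment that $\dot\theta=\omega$. Suppose that the generator is $\Sigma h+Y+B$, where $Y$ and $B$ are Hamiltonian, $Y=O(1)$ has only resonant entries, and $B=O(\Lambda^{-n})$. Initially this holds with $Y=0$ and $n=0$.

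Put $\Xi_{\mathbf{ab}}=B_{\mathbf{ab}}/(h_{\mathbf a}-h_{\mathbf b})$ on the nonresonant entries, and $\Xi_{\mathbf{ab}}=0$ on the others. Then $\Xi=O(\Lambda^{-n-1})$, and $[\Xi,\Sigma h]$ is minus the nonresonant part of $B$. The generator of the equation for $e^\Xi Z$ is
\[
e^\Xi(\Sigma h+Y+B)e^{-\Xi}+i(\omega\cdot\partial_\theta e^\Xi)e^{-\Xi}=\Sigma h+Y+B^{\rm res}+O(\Lambda^{-n-1}).
\]
It is Hamiltonian, because $\Sigma\Xi$ is skew-adjoint.

After $64$ steps the remainder is $O(N^{-1})$. Restoring $\dot\theta-\omega$ adds another term $O(N^{-1})$. We also move into the remainder the entries of $Y$ with $|k-k'|>\Lambda$, whose weighted operator norm is $O(e^{-\delta_0\Lambda/2})$. Thus a change of variables which is $O(1)$, as is its inverse, leads to
\begin{align}\label{reduced}
i\dot Z'=(\Sigma h+Y)Z'+BZ'+\text{forcing},
\end{align}
where $B$ has weighted operator norm $O(N^{-1})$.

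\emph{Step 2: the resonant part.} Let $k_\alpha=-\re A\alpha$, and call $\{|k-k_\alpha|\le\Lambda\}$ the \emph{window}. An entry of $Y$ with equal signs and $k\ne k'$ satisfies
\[
|k-k'|\,|k+k'-2k_\alpha|<\Lambda,\qquad 1\le|k-k'|\le\Lambda .
\]
So $k$ and $k'$ lie in the window. An entry with opposite signs satisfies $h(k)+h(k')<\Lambda$. So again $k$ and $k'$ lie in the window, and moreover $|\im A\alpha|<\Lambda$.

Outside the window, $\Sigma h+Y$ is therefore real and diagonal. Since $\varpi_t$ decreases in $t$, its flow does not increase the weighted norm there. On the window, $\varpi_t(k)\asymp\varpi_t(k_\alpha)$, and we use this constant weight instead. There are three cases.

\begin{itemize}
\item If $|\im A\alpha|\ge\Lambda$, there are no entries with opposite signs. So $Y$ is self-adjoint, and the weighted norm on the window does not increase.
\item If $\alpha\ne0$ and $|\im A\alpha|<\Lambda$, then \eqref{far} gives
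\[
\partial_t\log\varpi_t(k_\alpha)=-\frac{|k_\alpha|}{TN\Lambda}\le-\frac{\Lambda}{2T}.
\]
Since $\|Y\|\le C$, the weighted norm on the window again does not increase.
\item If $\alpha=0$, we bound the part of $Z'$ in the window directly by $C\|r_0\|_{L^2}$, and use \eqref{reduced} only outside the window. There the forcing that comes from $G'$ has weighted norm $O(e^{-c\Lambda})$ for some $c>0$, by analyticity.
\end{itemize}

In each case, apply Duhamel's formula and Gronwall's inequality to \eqref{reduced}. The term $BZ'$ costs a factor $e^{CT}$. Summing over $\alpha$ proves the lemma.
\end{proof}

\section{Dynamics}\label{sec.dynamics}

\subsection{The finite system}
Let $\cV$ be a double tree of depth $J$ with nonzero vertices. Number its triads by $j=1,\dots,n_0$. Given couplings $\Gamma_j$, consider the system in which each triad $(v;v',v'')$ contributes
\begin{align}\label{model}
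\bar\Gamma_j\,a_{v'}a_{v''}\ \text{ to }\ \frac{da_v}{d\sigma},\qquad
-\Gamma_j\,a_v\bar a_{v''}\ \text{ to }\ \frac{da_{v'}}{d\sigma},\qquad
-\Gamma_j\,a_v\bar a_{v'}\ \text{ to }\ \frac{da_{v''}}{d\sigma}.
\end{align}
It conserves $\sum|v|^2|a_v|^2$, even if the $\Gamma_j$ are complex and depend on $\sigma$.

Take $\Gamma_j=c_j$, where $c_j=1$ on the first tree and $c_j=-\eta$ on the second. We look for real solutions equal to $x_n$ on level $n$ of the first tree and to $y_n$ on level $n$ of the second, with $x_J=y_J$. Setting $x_{-1}=y_{-1}=0$, we get
\begin{align}\label{chain}
\begin{aligned}
x_n'&=x_{n-1}^2-x_nx_{n+1},\qquad y_n'=-\eta\,(y_{n-1}^2-y_ny_{n+1})\qquad(0\le n<J),\\
x_J'&=x_{J-1}^2-\eta\,y_{J-1}^2 .
\end{aligned}
\end{align}
This consists of two copies of the dyadic model of Katz and Pavlovi\'c \cite{KP}, with constant coefficients. The sum of the squares of the $2J+1$ unknowns is conserved.

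\begin{lemma}\label{orbit}
For every $\delta_1>0$ there are $\eta,\sigma_*>0$ and a solution of \eqref{chain} on the unit sphere with $x_0(0)^2>1-\delta_1$ and $y_0(\sigma_*)^2>1-\delta_1$.
\end{lemma}

\begin{proof}
Let $u=(u_0,\dots,u_J)$ solve the equations for $x$ with $\eta=0$ and $u(0)=(1,0,\dots,0)$. By induction on $n$, $u_n(\sigma)>0$ for $\sigma>0$. Since $u_J$ is increasing and bounded, $u_{J-1}^2$ is integrable. All derivatives of $u$ are bounded, so $u_{J-1}\to0$, and then $u_{J-1}'\to0$. The equation now gives $u_{J-2}\to0$, and so on. Hence $u\to(0,\dots,0,1)$.

Choose $0<\sigma_0<\sigma_1$ with $u_0(\sigma_0)^2>1-\delta_1$ and $u_J(\sigma_1)^2>1-\delta_1$. Put $h=u_J(\sigma_1)$, and start from
\[
x=(h,0,\dots,0),\qquad y_n=u_n(\sigma_1)\quad(n<J).
\]
For $\eta=0$ we have $x(\sigma)=hu(h\sigma)$, and the $y_n$ with $n<J$ are constant. So, given $\epsilon>0$, we can choose $\sigma_2$ large and then $\eta$ small so that, at time $\sigma_2$,
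\[
\sum_{n<J}x_n^2\le\epsilon^2,\qquad|(y_0,\dots,y_J)-u(\sigma_1)|\le\epsilon .
\]
We have $(\sum_{n<J}x_n^2)'=-2x_{J-1}^2x_J$. Therefore $\int_{\sigma_2}^\sigma x_{J-1}^2\le C\epsilon^2$ as long as $x_J\ge u_J(\sigma_0)/2$. In the variable $\eta(\sigma-\sigma_2)$, the vector $(y_0,\dots,y_J)$ then solves the time reversal of the equation for $u$, with an error of integral at most $C\epsilon^2$. By Gronwall's inequality,
\[
\big|y(\sigma)-u\big(\sigma_1-\eta(\sigma-\sigma_2)\big)\big|\le C\epsilon\qquad\text{for }0\le\eta(\sigma-\sigma_2)\le\sigma_1-\sigma_0,
\]
with $C$ independent of $\epsilon$ and $\eta$. For small $\epsilon$ this preserves the lower bound on $x_J$. At the final time, $y_0$ is close to $u_0(\sigma_0)$.
\end{proof}

\subsection{Approximation}\label{subsec.approx}
Now let $\cV\subset\Z[i]$ satisfy (T1)--(T3). For $v\ne v_*$, denote its parent by $\hat v$ and its sibling by $\check v$. Given a path $\theta(t)$, consider
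\begin{align}\label{bsys}
i\dot b_v=|Av|^2b_v+2\overline{Q(\theta)}\sum_{(v;v',v'')}b_{v'}b_{v''}+2Q(\theta)\,b_{\hat v}\bar b_{\check v}.
\end{align}
The sum is over the triads with parent $v$, and the last term is absent for the root. Again $\sum|v|^2|b_v|^2$ is conserved. Let $\Pi_\Lambda$ be the projection on the frequencies $|k|\le\Lambda$.

\begin{proposition}\label{approx}
Let $\theta^0\in\T^S$ and $b_v(0)=O(N^{-1})$. Let $\psi$ solve \eqref{NLS} with
\[
\psi_0=\Pi_\Lambda q(\theta^0,X_1)+\sum_{v\in\cV}b_v(0)e^{iAv\cdot X}.
\]
For large $N$ there is a path with $|\theta(t)-\theta^0-\omega t|\le CN^{-1}$ on $[0,TN]$ such that, with $b$ solving \eqref{bsys} and $M=\|\psi_0\|_{L^2}^2$,
\[
\Big\|e^{2iMt}\psi(t)-q(\theta(t),X_1)-\sum_vb_v(t)e^{iAv\cdot X}\Big\|_{\mathcal A}\le N^{-3/2},\qquad 0\le t\le TN.
\]
\end{proposition}

We first build an approximate solution. Write $\langle\cdot\rangle$ for the mean in $y$, and $P_\perp=1-\langle\cdot\rangle$. Put $W_1=\sum_vb_ve^{iv\cdot y}$.

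\begin{lemma}\label{ansatz}
Let $b=O(N^{-1})$ solve \eqref{bsys}. There is $W=W_1+O_{\rm an}(N^{-2})$, a function of $(\theta(t),b(t))$ with $\langle W\rangle=0$, such that
\[
i\partial_tW=\cH W+VW+q^2\bar W+P_\perp\big(2q|W_1|^2+\bar qW_1^2\big)+O_{\rm an}(N^{-3})
\]
whenever $|\dot\theta-\omega|\le N^{-1}$.
\end{lemma}

\begin{proof}
Let $p_\alpha=\re A\alpha$. By (T1), $|p_v|\asymp N$ for $v\in\cV$.

\emph{The potential.} Put $\mathcal L=D^2+V-i\omega\cdot\partial_\theta$ and
\[
\phi_v^1=-(2p_vD)^{-1}V,\qquad\phi_v^2=-(2p_vD)^{-1}\mathcal L\phi_v^1,\qquad\phi_v=1+\phi_v^1+\phi_v^2 ,
\]
where $D^{-1}$ acts on functions of mean zero. This makes sense because $\int V=0$ and $\int VD^{-1}V=0$. Then $(2p_vD+\mathcal L)\phi_v=\mathcal L\phi^2_v=O_{\rm an}(N^{-2})$. The function $W_2=\sum b_v\phi_ve^{iv\cdot y}$ equals $W_1+O_{\rm an}(N^{-2})$ and satisfies
\begin{align}\label{W2}
(i\partial_t-\cH-V)W_2=\sum_v\big(i\dot b_v-|Av|^2b_v\big)e^{iv\cdot y}+O_{\rm an}(N^{-3}).
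\end{align}

\emph{The other terms.} The expression $q^2\bar W_2+P_\perp(2q|W_1|^2+\bar qW_1^2)$ is a finite sum of terms $g\,e^{-i\Omega t+i\alpha\cdot y}$. Here $\Omega$ is the signed sum of the frequencies $|Av|^2$ of the factors $b_v,\bar b_v$, and $\alpha\ne0$ by (T1). Both $g$ and $\partial_tg$ are $O_{\rm an}(N^{-1})$ for the terms linear in $b$, and $O_{\rm an}(N^{-2})$ for the quadratic ones. With $\Omega'=|A\alpha|^2-\Omega$, the operator $\cH-i\partial_t$ acts on the amplitude of such a term as
\[
\Omega'+2p_\alpha D+D^2-i\partial_t .
\]
For the factors $\bar b_v$, $b_vb_{v'}$ and $b_v\bar b_{v'}$ respectively,
\[
\Omega'=2|Av|^2,\qquad 2Av\cdot Av',\qquad-2Av'\cdot A(v-v').
\]
By \eqref{dot}, (T2) and (T3), there are two possibilities.

If the term does not come from a triad, then $|\Omega'|\asymp N^2$. We add a corrector with amplitude $-g/\Omega'+2p_\alpha Dg/\Omega'^2$. It cancels the term up to $O_{\rm an}(N^{-3})$.

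If the term comes from a triad, then it is quadratic, $\alpha\in\cV$ and $\Omega'=O(1)$. The means $\int g\,dx$ of these terms make up exactly the sum in \eqref{W2}, by \eqref{bsys}. We add a corrector with amplitude $-(2p_\alpha D)^{-1}(g-\int g\,dx)$. It cancels the rest up to $O_{\rm an}(N^{-3})$.

All the correctors are $O_{\rm an}(N^{-3})$, so their contributions to $VW+q^2\bar W$ are acceptable errors. Let $W$ be their sum plus $W_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $U$ solve \eqref{lift} with $U(0)=\Pi_\Lambda q(\theta^0)+W_1(0)$. Write $U=U_0+w$ with $U_0=\langle U\rangle$. Put $z=\Phi(U_0)$, and define $\theta(t)$ continuously by $z_n=|z_n|e^{-i\theta_n}$ for $n\in S$. Let $b$ solve \eqref{bsys} for this path, and set
\[
r:=U-q(\theta)-W,\qquad\text{so that}\quad r_0=U_0-q(\theta).
\]
By analyticity of $q$,
\[
|\theta(0)-\theta^0|+|r(0)|_0+|M-m|\le CN^{-2}.
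\]
We work on an interval $[0,t_1]\subset[0,TN]$ on which $|r|_t\le N^{-3/2}$. There the $|z_n|$, $n\in S$, stay away from zero, so $\theta$ is well defined and $C^1$.

\emph{The mean in $y$.} Since $M=\|U_0\|_{L^2}^2+\|w\|_{L^2}^2$, the function $U_0$ solves \eqref{1d} with the additional term
\[
F=2\big(\langle|w|^2\rangle-\|w\|_{L^2}^2\big)U_0+\langle w^2\rangle\bar U_0+\langle|w|^2w\rangle
\]
on the right. We have $\langle|W_1|^2\rangle=\|W_1\|_{L^2}^2$, and $\langle W_1^2\rangle=0$ by (T1). So the terms of order $N^{-2}$ cancel. Using \eqref{algebra} and $\Lambda^{1/2}|r|_t\le N^{-1}$, we get
\begin{align}\label{F}
|F|_t\le C\big(N^{-3}+N^{-1}|r|_t\big).
\end{align}
In Birkhoff coordinates,
\[
\dot z_n=-i\omega_n(|z|^2)z_n+f_n,\qquad f=d\Phi(U_0)(-iF),\qquad\|f\|_{\ell^2}\le C|F|_t .
\]
The first term does not change $|z_n|$. By (B1) and the choice of $\theta$, the norm $\|r_0\|_{L^2}$ is comparable to the $\ell^2$ distance from $(|z_n|)_{n\in\Z}$ to $(\sqrt{I_{N,n}})_{n\in\Z}$, where $I_{N,n}=0$ outside $S$. Together with (B3), this gives
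\begin{align}
\|r_0(t)\|_{L^2}&\le CN^{-2}+CN^{-1}\int_0^t|r(t')|_{t'}\,dt',\label{r0}\\
|\dot\theta-\omega|&\le C\big(N^{-3}+|r|_t\big)\le N^{-1}.\label{thetadot}
\end{align}

\emph{The remainder.} By \eqref{thetadot}, Lemma \ref{ansatz} applies. The exact equation for $w$ is
\[
i\partial_tw=\cH w+2(|U_0|^2-M)w+U_0^2\bar w+P_\perp\big(2U_0|w|^2+\bar U_0w^2+|w|^2w\big).
\]
Subtract from it the equation for $W$. Likewise, subtract the equation for $q(\theta(t))$ from that for $U_0$. We find that $r$ solves \eqref{lineq} with
\[
G'=-2\big(\|U_0\|_{L^2}^2-m\big)q-i(\dot\theta-\omega)\cdot\partial_\theta q,\qquad
|G|_t\le C\big(N^{-3}+N^{-1}|r|_t\big).
\]
Indeed, $M-m$ and $\|U_0\|^2_{L^2}-m$ are $O(N^{-2})$. So each term of $G$ other than $F$ is either $O_{\rm an}(N^{-3})$, or linear in $r$ with a coefficient $O_{\rm an}(N^{-1})$, or at least quadratic in $r$.

Lemma \ref{linear} and \eqref{r0} now give
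\[
|r(t)|_t\le CN^{-2}+CN^{-1}\int_0^t|r(t')|_{t'}\,dt' .
\]
Hence $|r(t)|_t\le CN^{-2}$. This improves our assumption on $r$, so the estimate holds on all of $[0,TN]$. Integrating \eqref{thetadot} gives the bound on $\theta$. The bound on $\psi$ follows from \eqref{algebra}, since \eqref{project} does not increase $\|\cdot\|_{\mathcal A}$.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec.proof}

We make the choices in the following order.

First fix the maps $A$ of Section \ref{sec.resonances}. Take the double tree $\cV^0$ of Lemma \ref{tree} with $\delta'=\delta/4$, and let $R$ be the length of its root. Choose $\delta_1>0$ with
\[
2E\delta_1<\delta/4,\qquad \delta_1R^{2s-2}<1/2 .
\]
Lemma \ref{orbit} gives couplings $c_j$ and a solution $a^0$ of \eqref{model} on $[0,\sigma_*]$.

Next choose a positive integer $p_0$ with $p_0\cV^0\subset\Z[i]$. For the triads of $p_0\cV^0$ put $\tau_j=4\re(\gamma v'v'')$. By (T4), Proposition \ref{background} applies to these $\tau_j$ and $c_j$, with a small $\varepsilon$ to be fixed below. It gives $p,S,I,\theta^0,\kappa$. Set $\cV=pp_0\cV^0$, with root $v_*$. By \eqref{dot}, the triads of $\cV$ satisfy
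\[
\tau_j^N:=|Av|^2-|Av'|^2-|Av''|^2=2Av'\cdot Av''\longrightarrow p^2\tau_j .
\]
Let $I_N$ be the corresponding actions. Put
\[
\beta=\frac{\sqrt E}{|v_*|},\qquad T=\frac{\sigma_*}{\kappa\beta},\qquad b_v(0)=\frac\beta N\,a_v^0(0),
\]
and let $\psi$ be the solution in Proposition \ref{approx}. We prove the theorem at the scale $N'=pp_0N$. The time $TN$ is a fixed multiple of $N'$.

Write
\[
b_v(t)=\frac\beta N\,a_v(\sigma)e^{-i|Av|^2t},\qquad\sigma=\frac{\kappa\beta t}N .
\]
Then \eqref{bsys} becomes \eqref{model} with $\Gamma_j=2i\kappa^{-1}Q(\theta(t))e^{-i\tau_j^Nt}$. By \eqref{signal} and the bound on $\theta$,
\[
\Gamma_j=c_j+\frac i\kappa\,\mathcal E_j^N+\frac{i\beta}N\frac{d}{d\sigma}\mathcal O^N_j+O(N^{-1}).
\]
The second term has modulus at most $\varepsilon$. In the integral form of \eqref{model}, the third contributes $O(N^{-1})$ after an integration by parts. The conservation of $\sum|v|^2|a_v|^2$ bounds $a$ in terms of $\cV^0$ only. Gronwall's inequality therefore gives
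\begin{align}\label{close}
\limsup_{N\to\infty}\ \sup_{[0,\sigma_*]}|a-a^0|\le C_0\varepsilon ,
\end{align}
where $C_0$ depends only on $\cV^0$, the $c_j$ and $\sigma_*$. In particular it does not depend on $\varepsilon$.

By Proposition \ref{approx}, $\|\psi(t)\|_{L^\infty}\le C\varepsilon+o(1)$ with an absolute constant $C$. This gives (b) for small $\varepsilon$.

The frequencies $Av$ are distinct, and they are not real by \eqref{far}. So Proposition \ref{approx} also gives
\[
|Av|^2|\hat\psi(t,Av)|^2=E\frac{|v|^2}{|v_*|^2}|a_v(\sigma)|^2+o(1),
\]
and $Av/N'$ tends to $\zeta$ times the corresponding vertex of $\cV^0$. These modes carry kinetic energy $E+o(1)$ at all times. By conservation of energy,
\[
\|\nabla\psi(t)\|_{L^2}^2\le\|\nabla\psi_0\|_{L^2}^2+\tfrac12\|\psi_0\|_{L^4}^4\le E+C\varepsilon^2+o(1).
\]
Hence all other modes carry at most $C\varepsilon^2+o(1)$.

The orbit $a^0$ is constant on each level. It gives a fraction larger than $1-\delta_1$ of the energy to the leaves of the first tree at $\sigma=0$, and to those of the second at $\sigma=\sigma_*$. By \eqref{close}, the spectra at times $0$ and $TN$ are within $2E\delta_1+C_1\varepsilon+o(1)$ of the two leaf measures, with $C_1$ independent of $\varepsilon$. This proves (a), once $\varepsilon$ is small and $N$ is large.

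Finally, consider the integral in (c). The leaves of the first tree contribute at most $E+o(1)$. The other vertices contribute at most $E\delta_1R^{2s-2}+o(1)$. The background contributes $o(1)$, since its frequencies are at most $\Lambda$. This proves (c). \qed

\begin{proof}[Proof of Corollary \ref{sharp}]
Take $E=R^2/4$, $\mu=E\delta_{(1,0)}$ and $\nu=E\delta_{(K,0)}$ with $K\ge2$. Take $\delta<E/2$ so small that (a) and (b) give $\|\psi_0\|_1\le R$. By (b) and (c), $\|\psi_0\|_s\le C_s(1+\sqrt EN^{s-1})$. By (a),
\[
\|\psi(TN)\|_s\ge\sqrt{E/2}\,\big((K-1)N\big)^{s-1}.
\]
Suppose that $\vartheta<s-1$. Divide \eqref{affine} by $N^{s-1}$ and let $N\to\infty$. We obtain $(K-1)^{s-1}\le\sqrt2\,CC_s$, which is false for large $K$.
\end{proof}

\appendix

\section{Comparison with the upper bounds}\label{app.A}

We prove Proposition \ref{speed} by a standard modified energy argument, of the kind used in \cite{PTV}. We write $N^{a+}$ for $C_\epsilon N^{a+\epsilon}$, with $\epsilon>0$ arbitrary.

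The solution is bounded in $H^1$, hence in every $L^p$ with $p<\infty$, and $|\psi|^2\psi$ is bounded in $H^{1-\epsilon}$. The decoupling theorem \cite{BD} gives $\|e^{it\Delta}g\|_{L^4([0,1]\times\T_L)}\lesssim\|g\|_{\epsilon}$ for every lattice. By Duhamel's formula, $\psi$ is bounded in $L^4_tW^{1-\epsilon,4}$ on every time interval of length one.

We may assume that $f$ is real. Let $\mathfrak m$ be the Fourier multiplier with symbol $f(\xi/N)|\xi/N|^2$, and put $\mathcal M=\int\psi\,\overline{\mathfrak m\psi}$. Then
\[
\int f\,d\cS_N[\psi]=N^2\mathcal M,\qquad\dot{\mathcal M}=2\im\int|\psi|^2\psi\,\overline{\mathfrak m\psi}.
\]
Split $\psi=u+w$ by a smooth cutoff at frequency $cN$. Take $c$ so small that $\mathfrak mu=0$ and $\mathfrak m(|u|^2u)=0$. In $L^4_{t,X}$ on a unit time interval,
\[
\|w\|\le N^{-1+},\qquad\|\nabla u\|\le N^{0+},\qquad\|\Delta u\|\le N^{1+}.
\]
Call a term \emph{acceptable} if its $L^1$ norm on such an interval is at most $N^{-3+}$.

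The terms of $\dot{\mathcal M}$ with at least three factors $w$ are acceptable. The term $\im\int|u|^2w\,\overline{\mathfrak mw}$ is a commutator. It is bounded by $CN^{-1}\|\nabla|u|^2\|_{L^2}\|w\|_{L^4}^2$, so it is acceptable as well. There remains $\int u^2\bar w\,\overline{\mathfrak mw}$.

Put $w'=(-\Delta)^{-1}\mathfrak mw$ and $\mathcal B=\int u^2\bar w\,\bar w'$. Then $\|w'\|_{L^2}+|\mathcal B|\lesssim N^{-3}$. Using the equation and integrating by parts,
\[
\dot{\mathcal B}=2i\int u^2\bar w\,\overline{\mathfrak mw}-i\int\big(2\nabla(u^2)\cdot\nabla\bar w'+\Delta(u^2)\bar w'-2u\,\Delta u\,\bar w'\big)\bar w+\text{sextic terms}.
\]
In $L^4_{t,X}$ we have $\|w'\|\le N^{-3+}$ and $\|\nabla w'\|\le N^{-2+}$, so the second integral is acceptable. Each sextic term is bounded by $C\|w'\|_{L^2}$ or by $CN^{-2}\|w\|_{L^2}$. Thus $\frac d{dt}(\mathcal M+\re\mathcal B)$ is acceptable, and
\[
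|\mathcal M(t)-\mathcal M(0)|\le(1+|t|)N^{-3+}.
\]
Multiplying by $N^2$ finishes the proof. \qed

\begin{thebibliography}{99}

\bibitem{BC} J. Bernier and N. Camps, \emph{Long time stability for cubic nonlinear Schr\"odinger equations on non-rectangular flat tori}, arXiv:2402.04122.

\bibitem{B96} J. Bourgain, \emph{On the growth in time of higher Sobolev norms of smooth solutions of Hamiltonian PDE}, Int. Math. Res. Not. (1996), 277--304.

\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015), 351--389.

\bibitem{CF} R. Carles and E. Faou, \emph{Energy cascades for NLS on the torus}, Discrete Contin. Dyn. Syst. 32 (2012), 2063--2077.

\bibitem{C1} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.

\bibitem{C2} X. Chen, \emph{A note on the sharp growth of Sobolev norms for the defocusing cubic NLS on the square torus}, arXiv:2612.24938.

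\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.

\bibitem{DG} Y. Deng and P. Germain, \emph{Growth of solutions to NLS on irrational tori}, Int. Math. Res. Not. (2019), 2919--2950.

\bibitem{GG} F. Giuliani and M. Guardia, \emph{Sobolev norms explosion for the cubic NLS on irrational tori}, arXiv:2110.15845.

\bibitem{GrK} B. Gr\'ebert and T. Kappeler, \emph{The Defocusing NLS Equation and Its Normal Form}, European Mathematical Society, Z\"urich, 2014.

\bibitem{GK} M. Guardia and V. Kaloshin, \emph{Growth of Sobolev norms in the cubic defocusing nonlinear Schr\"odinger equation}, J. Eur. Math. Soc. 17 (2015), 71--149.

\bibitem{HPSW} A. Hrabski, Y. Pan, G. Staffilani and B. Wilson, \emph{Energy transfer for solutions to the nonlinear Schr\"odinger equation on irrational tori}, arXiv:2107.01459.

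\bibitem{KP} N. H. Katz and N. Pavlovi\'c, \emph{Finite time blow-up for a dyadic model of the Euler equations}, Trans. Amer. Math. Soc. 357 (2005), 695--708.

\bibitem{M} J.-C. Molnar, \emph{Features of the nonlinear Fourier transform for the dNLS equation}, Ph.D. thesis, Universit\"at Z\"urich, 2016.

\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017), 1123--1147.

\bibitem{St} G. Staffilani, \emph{On the growth of high Sobolev norms of solutions for KdV and Schr\"odinger equations}, Duke Math. J. 86 (1997), 109--142.

\bibitem{SW} G. Staffilani and B. Wilson, \emph{Stability of the cubic nonlinear Schr\"odinger equation on irrational tori}, arXiv:1806.01635.

\end{thebibliography}

\end{document}
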